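\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\newenvironment{pf}{\begin{trivlist}\item[]{\bf Proof.\ }}
{\mbox{}\hfill\rule{.08in}{.08in}\end{trivlist}}

\def\Z{\mathbb{Z}}
\def\Sym{\mathrm{Sym}}
\def\ab{\mathrm{ab}}
\def\eps{\varepsilon}

\title{Subexponential growth, spheres and F\o lner sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct groups of intermediate growth, and regular coverings of compact manifolds, in which infinitely many balls have almost all their volume next to their boundary. Thus subexponential growth does not force balls to be a F\o lner sequence.

\vspace{0.1cm} \noindent {\bf Keywords:} Growth of groups, F\o lner sets, bounded geometry, coverings, wreath products.

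\vspace{0.1cm} \noindent {\bf MSC Subject:} 20F69, 20E22, 53C20.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper is about the derivative of growth functions. R. Grimaldi and P. Pansu, \cite{GP}, described the growth types of manifolds of bounded geometry by an elementary condition on this derivative, which leaves a lot of freedom. The examples which motivate the subject, regular coverings of compact manifolds and Cayley graphs, are homogeneous, and one expects more regularity from them. The first question is whether, when their growth is subexponential, its derivative is negligible compared with the function itself.

\begin{defi}
Let $\Gamma$ be a group with a finite symmetric generating set, and let $\gamma(n)$ be the number of elements of length at most $n$. Growth is {\em subexponential} if $\log\gamma(n)=o(n)$, and {\em intermediate} if moreover $\gamma$ is not bounded by a polynomial. We say that $\Gamma$ has {\em thin spheres} if $\gamma(n+1)/\gamma(n)$ tends to $1$.
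\end{defi}

Spheres are thin exactly when balls form a F\o lner sequence. The following observation is behind the classical proof that groups of subexponential growth are amenable, \cite{AS}.

\begin{prop}
\label{density}
If growth is subexponential, then $\gamma(n+1)/\gamma(n)$ tends to $1$ along a set of integers of density one.
\end{prop}

For polynomial growth no radius needs to be excluded: by the theorems of Gromov and Pansu, \cite{Gro, Pa}, $\gamma(n)$ is then asymptotic to $cn^d$. See \cite{Te} for a direct proof that spheres are thin in this case. Whether consecutive values of a subexponential growth function are always asymptotic is a question of R. Grigorchuk, see problem (G7) in \cite{BMS}. Our main result answers it negatively.

\begin{thm}
\label{main}
For every $\eps>0$, there exist a group of intermediate growth and a finite symmetric generating set such that
$$\gamma(n-1)\leq\eps\,\gamma(n)\quad\text{for infinitely many } n.$$
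\end{thm}

In particular, balls are not a F\o lner sequence. Neither the ratio of consecutive balls nor the ratio of consecutive spheres has a limit, since such a limit would have to be $1$. The same phenomenon occurs in Riemannian geometry.

\begin{thm}
\label{cover}
Let $m\geq3$ and $\eps>0$. There exist a regular covering of a compact Riemannian $m$-manifold, of subexponential volume growth, and a constant $C$ such that
$$vol(B(o,t))\leq\eps\,vol(B(o,t+C))$$
for a sequence of radii $t$ tending to infinity.
\end{thm}

Groups with prescribed or oscillating intermediate growth were constructed by Bartholdi and Erschler, Kassabov and Pak, and Zheng, \cite{BE, KP, Zh}. These results control $\log\gamma$ at best up to multiplicative constants, so they do not see the ratio $\gamma(n+1)/\gamma(n)$. We borrow from them the use of permutational wreath products, and of diagonal products with sparse finite factors. Subexponential growth will come from a contracting wreath recursion, as in \cite{Gri}. The contraction is obtained by counting passages through three edges which cannot be open simultaneously, an idea from \cite{Ne, BNZ}. What we add is an exact computation of the length of most elements.

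The proof of Theorem \ref{main} is an alternative: either one of a list of auxiliary groups already fails to have thin spheres, or these groups can be used to build one which does. It says nothing about the first Grigorchuk group. An outline is given in subsection \ref{sketch}.

\section{Preliminaries}

\subsection{Most spheres are thin}

The numbers $\log(\gamma(i+1)/\gamma(i))$, $i<n$, are nonnegative and their sum is $o(n)$. Hence they tend to $0$ in density. This is Proposition \ref{density}.

\subsection{Words}

Let $L$ and $R$ be finite groups and $F=L*R$. A {\em word of length $n$} is an expression
$$y_0x_1y_1\cdots x_ny_n,\qquad x_i\in L,\ y_i\in R,$$
where trivial letters are allowed. We call $x_i$ the $i$-th {\em step}. The {\em length} of an element in a quotient of $F$ is the least length of a word representing it. All such quotients are equipped with the generating set $RLR$, so the ball of radius $n\geq1$ consists of the elements of length at most $n$. Elements of the abelianization $F^{\ab}$ have length at most $1$.

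We think of a homomorphism $F\to\Gamma'\wr\Sym(X)$ as follows. There is a {\em particle} at each point of $X$. As a word is read from left to right, particles move and {\em receive} elements of $\Gamma'$. The {\em section} $w_v$ of $w$ is the product of the elements received by the particle which started at $v$.

\subsection{Expanders}

\begin{lem}
\label{exp}
There are constants $c,C>0$ with the following property. For every $N_0\geq1$, there is a finite quotient $E$ of $\Z/3*\Z/2$, through which the abelianization factors, such that for all $t\geq0$, the proportion of elements of length $\leq N_0-t$ and that of elements of length $>N_0+t$ are both at most $Ce^{-ct}$.
\end{lem}

\begin{pf}
Let $E_i$ be the congruence quotient of level $6^i$ of $PSL_2(\Z)=\Z/3*\Z/2$. The abelianization factors through $E_1$. By Selberg's theorem, the $E_i$ are expanders, see \cite{Lu}: multiplication by the generating set increases the size of every subset of density $\leq1/2$ by a factor at least $e^c$. Let $m_i$ be the least radius of a ball of density $>1/2$. Applying expansion to balls and to their complements gives both estimates for $N_0=m_i$. The ball of radius $m_i$ in $E_{i+1}$ has density at least $1/432$, so $m_{i+1}-m_i$ is bounded above. Since $m_i$ tends to infinity, every $N_0$ is at bounded distance from some $m_i$.
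\end{pf}

\section{Construction of thick spheres}

\subsection{Scheme of the construction}
\label{sketch}

A thick sphere appears in a finite group when most elements have exactly the same length. Lamplighter groups with large lamps have this property (Lemma \ref{base}), but they grow fast and need many generators.

The main tool is a {\em piece}, a finite set $X$ which turns a group $\Gamma'$ into a subgroup of $\Gamma'\wr\Sym(X)$. It slows growth by a factor $2/3$ (Lemma \ref{contract}), it can reduce the number of generators, and it preserves the concentration of lengths (Proposition \ref{piece}). Stacking pieces yields finite groups with a fixed number of generators, slow growth and a thick sphere.

There remains to put infinitely many of them in one group. At the scale of each of them, the following ones form an infinite background, which could blur the thick sphere. Proposition \ref{thick} shows that this does not happen if the background has thin spheres. The proof of Theorem \ref{main} is completed in subsection \ref{end}.

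\subsection{Rigid elements}

Put $M=(\Z/2)^4$. The groups $L$ below have a distinguished direct factor $K\times M$, where $K$ is an elementary abelian $2$-group. Its elements are called {\em near} letters.

\begin{defi}
Let $\Gamma$ be a quotient of $F=L*R$. An element $w\in F$ is {\em $N$-rigid in $\Gamma$}, with {\em labels} $\lambda^-,\lambda^+\in K$, if the following holds.
\begin{itemize}
\item[(R1)] Some word $x_1y_1\cdots y_{N-1}x_N$, with $x_1$ and $x_N$ near, has the same images as $w$ in $\Gamma$ and in $F^{\ab}$.
\item[(R2)] Every word $y_0x_1\cdots x_ny_n$ with the same image as $w$ in $\Gamma$ satisfies
$$n\geq N+\epsilon^-+\epsilon^+.$$
Here $\epsilon^-=1$ if $y_0=1$ and $x_1$ is a near letter whose $K$-coordinate differs from $\lambda^-$, and $\epsilon^-=0$ otherwise. One defines $\epsilon^+$ in the same way from $y_n$, $x_n$ and $\lambda^+$.
\end{itemize}
\end{defi}

The image of an $N$-rigid element has length exactly $N$.

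\begin{lem}
\label{base}
Let $L=K\times M$, let $R=Q$ be a nontrivial finite group acting regularly on itself, and let $\Gamma=K\wr Q$, where a letter of $L$ gives its $K$-coordinate to the particle standing at $1$. If all sections of $w$ are nonzero and its image in $Q$ is nontrivial, then $w$ is $|Q|$-rigid. Its labels are the sections of the particles which start and end at $1$, respectively.
\end{lem}

\begin{pf}
These two particles are distinct. Serve every particle once, these two being first and last, and put the image of $w$ in $M$ into any step. This gives (R1). Conversely, every particle must be served. If $\epsilon^-=1$ (resp. $\epsilon^+=1$), the first (resp. last) one must be served twice.
\end{pf}

\begin{lem}
\label{side}
Let $L=L_1\times L_2$, $R=R_1\times R_2$, and let $\Gamma_i$ be a quotient of $F_i=L_i*R_i$. Assume that the projection $L\to L_1$ restricts to the identity $K\times M\to K\times M$ between near subgroups. Let $w\in F$ have projections $w_i\in F_i$. Assume that $w_1$ is $N$-rigid in $\Gamma_1$, and that $w_2$ has length $\leq N-4$ in the image of $F_2$ in $\Gamma_2\times F_2^{\ab}$. Then $w$ is $N$-rigid, with the same labels, in every quotient of $F$ lying between its image in $\Gamma_1\times\Gamma_2\times F^{\ab}$ and $\Gamma_1$.
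\end{lem}

\begin{pf}
(R2) follows by projection to $F_1$. For (R1), take the word provided for $w_1$, and lift its first and last letters to near letters of $L$. Let $\xi$, $\xi'$ be their $L_2$-coordinates. Then $\xi^{-1}w_2\xi'^{-1}$ has length $\leq N-2$, and a word for it fits in the remaining positions.
\end{pf}

\subsection{The piece}
\label{thepiece}

Let $r$ be a large multiple of $6$, to be fixed once and for all in subsection \ref{upper}. Let $X$ be a set of $r$ points, divided into six {\em clusters}
$$C_0,\quad C_i=\{p_i,s_i,q_i\}\ (i=1,2),\quad C_i=\{p_i,q_i\}\ (i=3,4,5).$$
The large cluster $C_0$ contains distinct points $q_0,z_0,z_1,z_2,z_3$. The group $W=\prod_i\Sym(C_i)$ acts on $X$. Clusters are joined in a row by the edges $e_i=\{q_{i-1},p_i\}$, $1\leq i\leq5$. Let $(\mu_1,\ldots,\mu_4)\in M$ {\em open} $e_i$, i.e. exchange its ends, if $\mu_i=1$, where $\mu_5=\mu_3+\mu_4$. The edges $e_3,e_4,e_5$ are called {\em gates}. An element of $M$ opens either none or exactly two of them. Crossing an edge away from $C_0$ is called {\em outward}, and towards $C_0$ {\em inward}.

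Let $F'=L'*R'$, where $L'=B^4$ for some group $B$, and where the near subgroup of $L'$ is $K'\times M$ with $K'=K\times A$. Put
\begin{equation}
\label{L}
L=K\times M\times(A\times M)\times R'\times B^3,\qquad R=W,\qquad F=L*R.
\end{equation}
The first two factors form the near subgroup of $L$. Define $\psi:F\to F'\wr\Sym(X)$ as follows. Letters of $R$ only move particles. A letter $(\kappa,\mu,\alpha,y,b_1,b_2,b_3)$ of $L$ moves particles by $\mu$, and gives
\begin{itemize}
\item the near letter $\kappa\in K$ to the particle at $s_1$,
\item the near letter $\alpha\in A\times M$ to the particle at $s_2$,
\item $(1,b_1,b_2,b_3)\in L'$ to the particle at $z_0$,
\item $(b_i,1,1,1)\in L'$ to the particle at $z_i$, for $i=1,2,3$,
\item $y\in R'$ to the particle at $q_5$.
\end{itemize}
These points, called {\em sites}, are fixed by $M$, so $\psi$ is a homomorphism. Sites other than $q_5$ are {\em left sites}. Note that the four factors of $L'$ are fed by three factors of $L$. This is what saves generators.

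\begin{lem}
\label{contract}
\begin{enumerate}
\item The lengths of the sections of a word of length $n$ add up to at most $\frac23n+r$.
\item $\psi([F,F])$ contains $[F',F']^X$.
\end{enumerate}
\end{lem}

\begin{pf}
Letters received at left sites merge as long as the particle does not visit $q_5$. So a section of length $\ell$ requires at least $\ell-1$ outward crossings of each gate. There are at most $2n$ outward crossings of gates altogether. This gives (1).

Any two particles can be brought to prescribed points of $C_0$, and any particle to $q_5$, without anyone receiving a letter. Conjugating letters of $L$ by such motions, one gets for all $u\in F'$ and $v\neq v'$ an element with trivial permutation, with section $u$ at $v$, and with trivial sections outside $\{v,v'\}$. The commutator of two such elements, supported in $\{v,v'\}$ and $\{v,v''\}$ with $v'\neq v''$, is supported at $v$. This gives (2).
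\end{pf}

\begin{prop}
\label{piece}
Assume that every element of $[B,B]$ is a commutator. Let $\Gamma'$ be a quotient of $F'$, and $\Gamma$ the image of $F$ in $\Gamma'\wr\Sym(X)$. Let $w\in F$ and $N\geq5$. Assume that all sections $w_v$ are $N$-rigid in $\Gamma'$, and that all their labels $\lambda_v^\pm$ have nonzero components both in $K$ and in $A$. Then $w$ is $T(N)$-rigid in $\Gamma$, where
$$T(N)=\tfrac32r(N-1)+13.$$
Its labels are the $K$-components of $\lambda^-_{v}$ and $\lambda^+_{v'}$, where $v$ starts at $s_1$ and $v'$ ends at $s_1$.
\end{prop}

The next two subsections prove this. We write $m=r(N-1)$ and $T=T(N)$.

\subsection{The lower bound}

Let a word of length $n$ have the same image as $w$ in $\Gamma$. For each particle $v$, cut the list of steps at which it stands on a site into maximal runs, spent either on left sites or on $q_5$. Multiplying the letters received in each run yields a word which represents $w_v$ in $\Gamma'$. By (R2), there are at least $N+\epsilon_v^-+\epsilon_v^+$ left runs. Keep $N$ consecutive ones, leaving out the first left run if $\epsilon_v^-=1$ and the last one if $\epsilon_v^+=1$.

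Between two consecutive kept runs, the particle travels to $q_5$ and back. In each of these $m$ journeys, mark an outward crossing of $e_3,e_4,e_5$, in this order, before the visit to $q_5$, and an inward crossing of $e_5,e_4,e_3$ after it.

We claim that the first marked crossing of $e_3$ occurs at a step $t^-\geq4+\epsilon^-$. Let $v$ be the particle which makes it. There are three cases for its first kept run.
\begin{itemize}
\item It is preceded by a visit to $q_5$. Then $v$ has crossed three gates and visited a left site since, so $t^-\geq6$.
\item During this run $v$ receives a nontrivial letter at some $z_i$, say at step $t$. Then it must cross $e_1$ and $e_2$, so $t^-\geq t+3$. If $\epsilon^-=1$, the first step is a near letter, so $t\geq2$.
\item Otherwise, this is the first run of $v$, its product is a near letter, and $\epsilon_v^-=0$. So the $K'$-coordinate of this product is $\lambda_v^-$. Hence $v$ visits both $s_1$ and $s_2$, and $t^-\geq4$. If $t^-=4$, then $v$ stands at $s_1$ at step $1$ and at no other step of the run. The $K$-coordinate of the first step is then the $K$-component of $\lambda_v^-$, and $\epsilon^-=0$.
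\end{itemize}
Symmetrically, the last marked crossing of $e_3$ occurs at a step $t^+\leq n-3-\epsilon^+$.

For $i=3,4,5$, let $I_i$ be the interval of steps from the first to the last marked crossing of $e_i$. Then $I_i\subset[t^-+i-3,\,t^+-i+3]$. When $I_i$ begins, there are respectively $6$, $4$, $2$ particles beyond $e_i$. Each of them must cross $e_i$ inward before its own first marked crossing of $e_i$. This inward crossing is unmarked and occurs during $I_i$. There are also $m$ marked inward crossings. So the gates are opened, during their respective intervals, at least $3m+12$ times in all. Each step contributes at most $2$ to this count, and steps $t^\pm$ at most $1$. Thus $2(t^+-t^-)\geq3m+12$, and
$$n\geq\tfrac32m+13+\epsilon^-+\epsilon^+.$$
This is (R2).

\subsection{The upper bound}
\label{upper}

We build a word $x_1y_1\cdots x_T$ as in (R1). Constants $c_0,c_1,\ldots$ are absolute. In particular they do not depend on $r$, $N$ or $B$.

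\subsubsection{The timetable}

We first fix all motions outside $C_0$. Declare the six particles which lie beyond $e_3$ at step $4$ to be {\em incoming}. Particles which enter this region are {\em outgoing} until they reach $C_5$, and incoming afterwards. To {\em operate} a gate means to open it with an outgoing particle at its left end and an incoming one at its right end, each direction being served first in, first out. In particular, when $e_5$ is operated, the older particle of $C_5$ leaves and the other one stands at $q_5$. At steps $4,\ldots,T-3$, operate the gates in the order
$$\{e_3\},\ \{e_3,e_4\},\ \big(\{e_3,e_4\},\{e_3,e_5\},\{e_4,e_5\}\big)^{m/2+1},\ \{e_3,e_4\},\ \{e_3\}.$$
After these steps, the numbers of outgoing particles in $C_3$ and $C_4$ are
$$(1,0),\ (1,1),\ \big((1,2),(2,1),(1,1)\big)^{m/2+1},\ (1,2),\ (2,2).$$
So the required particles are always available, and letters of $W$ put them in place. The gate $e_3$ is operated $m+6$ times. Hence exactly the first $m$ particles sent through it visit $q_5$ and come back. Call these passages {\em trips}. At steps $4$ and $T-3$ a second gate has to open. Let it be $e_5$; it exchanges two particles which are not on a trip. Divide the trips, in their order, into $N-1$ {\em rounds} of $r$ trips.

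Open $e_1$ and $e_2$ at steps $2,3,T-2,T-1$, and whenever $e_3$ is operated. Just before each of these steps, and before step $T$, rotate $C_1$ and $C_2$. Use the rotation $p_i\to s_i\to q_i\to p_i$ until the middle of the second round, and its inverse afterwards. Then the first $r+1$ trips stop at $s_1$ and $s_2$ on their way out, and the last $r$ trips stop at $s_2$ and $s_1$ on their way back. The first trip is made by the particle which is at $s_1$ at step $1$. The last trip reaches $s_1$ at step $T$, which involves no motion.

There is some freedom at the start. We may give $x_1$ any coordinate in $M$. In each of $C_1,\ldots,C_5$, we may precede $y_1$ with a transposition fixing $s_1$. This only changes which particles occupy the points other than $s_1$ when the timetable starts. We use this freedom to give our word the same image as $w$ in the near factor $M$ and in each $\Sym(C_i)^{\ab}$, $i\geq1$.

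\subsubsection{Assigning particles}

The timetable splits the time spent outside $C_0$ into {\em excursions}, each lasting at most $c_0$ steps. At most $c_0$ of them contain no trip: some are under way at the start, two are caused by the reversal of the rotations, and the others begin after the last trip has left $C_0$. Consecutive trips return to $C_0$ at most $c_0$ steps apart, and at most $\frac23t+c_0$ of them return during any $t$ consecutive steps.

By means of $\Sym(C_0)$, we choose which particle makes each excursion starting from $C_0$. Let $c_1$ be a large constant, specified below, and let $r$ be much larger than $c_1$. In each round, every particle makes one trip, in an order chosen as follows.
\begin{itemize}
\item The first round begins with the particles whose initial excursion contains a trip. It ends with the other particles which are initially outside $C_0$.
\item The last round ends with the particles which $w$ sends to the final positions of the trips not yet back in $C_0$. It begins with the other particles which $w$ sends outside $C_0$. The latter then make the corresponding final excursions.
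\item The intermediate rounds are ordered so that no particle is among the last $c_1$ of a round and the first $c_1$ of the next one.
\end{itemize}
Between two of its trips, a particle thus {\em rests} in $C_0$ for at least $c_1-c_0$ steps. The remaining excursions are given to particles which are far from both ends of a rest, or have finished their trips. Finally, $y_{T-1}$ puts the particles of $C_0$ where $w$ does.

Our word now induces the same permutation of $X$ as $w$. Comparing signs, it also has the same image as $w$ in $\Sym(C_0)^{\ab}$.

\subsubsection{Giving out letters}

For each particle $v$, choose a word for $w_v$ as in (R1). Its $N-1$ letters from $R'$ are given at $q_5$, during the trips of $v$. Its first and last letters are near. They are given at $s_1$ and $s_2$, on the way out in the first round and on the way back in the last one. Then $x_1$ and $x_T$ are near letters, as required.

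The first trip of the second round also stops at $s_1$ and $s_2$ on its way out. There we give an extra near letter, chosen so that our word has the same image as $w$ in the factors $K$ and $A\times M$ of \eqref{L}. We divide the second letter of that particle by this central element.

It remains to give a prescribed element of $L'=B^4$ during each of the $r(N-2)$ rests. Each rest has four {\em slots}, numbered $0,\ldots,3$, to be filled with elements of $B$. The chosen words have the same abelian images as the sections $w_v$. Therefore, in $L'^{\ab}$, the sum of the prescribed elements equals the sum of the letters which $w$ gives at $z_0,\ldots,z_3$. In particular,
\begin{equation}
\label{sum}
\text{in } B^{\ab},\quad\sum(\text{slots } 0)=\sum(\text{slots } 1,2,3).
\end{equation}
Whatever is actually given at the $z_i$ satisfies the same relation.

Group the rests in triples, in the order in which they begin. A triple is served in four steps, once the next triple has arrived. In three of these steps, one of its members stands at $z_0$ and the next triple stands at $z_1,z_2,z_3$. This corrects slots $1,2,3$. In the fourth step, the triple stands at $z_1,z_2,z_3$ and a member of the next triple at $z_0$. This corrects slots $0$. Only the next triple is disturbed. Triples arrive once every $9/2$ steps, up to bounded error, and $4<9/2$. So each is served within $c_2$ steps of its arrival.

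We treat the last two triples differently. In one step, we can multiply slot $i\geq1$ of one particle and slot $0$ of another by any common element of $B$, and change nothing else. Such pairs of slots form a connected graph on $24$ vertices. Following a spanning tree, $23$ steps correct all slots but one. By \eqref{sum}, the error in the last slot lies in $[B,B]$, so it is a commutator. It is corrected in four steps, using two different neighbours of this slot.

We choose $c_1$ large compared with $c_0$ and $c_2$, so that all this takes place during the rests. Our word now has the same image as $w$ in $\Gamma$. Its abelian images in the factors $R'$ and $B^3$ of \eqref{L} are determined by those of the letters given at $q_5$ and $z_0$, so they also agree with those of $w$. This proves (R1), and completes the proof of Proposition \ref{piece}. From now on $r$ is fixed, and $r\geq12$.

\subsection{Towers}

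Let $D=\Z/2\times\Z/3\times\mathrm{Alt}(5)\times W$. In any power of $D$, every element of the commutator subgroup is a commutator, \cite{Or}. For $j\geq0$ put
$$K_j=(\Z/2)^{r(j+1)^2},\qquad A_j=(\Z/2)^{r(2j+3)},\qquad K_{j+1}=K_j\times A_j.$$
Let $\beta=10r$ or $1000r$, and put
$$b_j=\beta(j+10)^2,\qquad L_j=(D^{b_j})^4,\qquad R_j=W\times D^{b_j/10},\qquad F_j=L_j*R_j.$$
Since $b_{j+1}\leq1.21\,b_j$, one has
$$4b_j\geq r(j+2)^2+8+(1+b_{j+1}/10)+3b_{j+1}+b_j/10.$$
So we can write $L_j=L_j^0\times\Sigma_j$, where
$$L_j^0=K_j\times M\times(A_j\times M)\times R_{j+1}\times(D^{b_{j+1}})^3,$$
and where $\Sigma_j$ has $D^{b_j/10}$ as a direct factor. The near subgroup of $L_j$ is that of $L_j^0$. We call $\Sigma_j\subset L_j$ and $D^{b_j/10}\subset R_j$ the {\em spare} factors.

Projecting $F_j$ to $F_j^0=L_j^0*W$ and applying $\psi$ gives a map $F_j\to F_{j+1}\wr\Sym(X)$. By iteration, we get {\em recursions} $F_k\to F_j\wr\Sym(X^{j-k})$ for $k\leq j$. We keep this notation for $\beta=1000r$, and write $\bar L_j$, $\bar R_j$, $\bar F_j$ for $\beta=10r$.

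Let $G_k$ be the quotient of $F_k$ by the increasing union of the kernels of the recursions. Spare letters are trivial in $G_k$. The {\em background group} $\hat G_k$ is the image of $F_k^0$ in $G_k\times(F_k^0)^{\ab}$.

\begin{lem}
\label{subexp}
Let $\Gamma$ be a quotient of $F_k$. Assume that for each $j\geq k$, it is a quotient of the image of $F_k$ in the product of $F_j\wr\Sym(X^{j-k})$ with some finite group. Then $\Gamma$ has subexponential growth. In particular, so has $\hat G_k$.
\end{lem}

\begin{pf}
By Lemma \ref{contract}, the sections at depth $j$ of a word of length $n$ have total length at most $(2/3)^{j-k}n+O(1)$. Hence
$$\limsup_{n\to\infty}\frac{\log\gamma(n)}n\leq(2/3)^{j-k}\log(2|L_j||R_j|).$$
The logarithm is $O(j^2)$, so the right hand side tends to $0$ as $j\to\infty$.
\end{pf}

\subsection{Decorations}

Fix $k$. The spare factors are large enough to write
$$\Sigma_k=\bar L_k\times\Z/3\times U,\qquad R_k=W\times\bar R_k\times\Z/2\times U'.$$
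Let $\nu:L_k^0\to K_k\times M$ be the projection, viewed as a map to the near subgroup of $\bar L_k$, which is central. Replace the coordinate $\bar x\in\bar L_k$ of a letter $(x,\bar x,\ldots)$ of $L_k$ with $\nu(x)\bar x$. This is a new direct product decomposition of $L_k$. In it, the projections to $L_k^0$ and to $\bar L_k$ both restrict to the identity on near letters, as required in Lemma \ref{side}. We obtain a surjection
$$F_k\to F_k^0\times\bar F_k\times(\Z/3*\Z/2).$$

For $h>k$, let $Q=\mathrm{Alt}(5)^{rh}$, a direct factor of $\bar R_h$. Projecting $\bar L_h$ to $K_h\times M$ and $\bar R_h$ to $Q$ makes $K_h\wr Q$ a quotient of $\bar F_h$, as in Lemma \ref{base}. Let $P$ be the image of $\bar F_k$ in $(K_h\wr Q)\wr\Sym(X^{h-k})$.

\begin{defi}
A {\em decoration at depth $k$} is the image $\Phi$ of $F_0$ in
$$(P\times E\times F_k^{\ab})\wr\Sym(X^k),$$
where $P$ is as above for some $h$, and $E$ is as in Lemma \ref{exp}.
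\end{defi}

Decorations are finite groups.

\begin{prop}
\label{thick}
Let $\Delta$ be the image of $F_0$ in the product of $G_0$ with finitely many decorations, at distinct depths less than $k$. Assume that $\hat G_k$ has thin spheres. Then there exist arbitrarily large $n$ and decorations $\Phi$ at depth $k$ such that the image $\Delta'$ of $F_0$ in $\Delta\times\Phi$ satisfies $\gamma(n-1)\leq\frac12\gamma(n)$.
\end{prop}

\subsection{Proof of Proposition \ref{thick}}

We let $h$ tend to infinity. Constants may depend on $k$ and $\Delta$, but not on $h$. Let $N$ be obtained by applying the function $T$ to $|Q|$, $h-k$ times. Let $n$ be obtained by applying it $k$ more times. Choose $E$ by Lemma \ref{exp} with $N_0=N-t_0$, where $t_0$ is a large constant.

Put $V=X^k$. An element $g\in\Delta'$ has sections $(f_v,\eta_v,\xi_v)\in P\times E\times\hat G_k$, $v\in V$. It is determined by them and by an element of a fixed finite set. Let $\Omega\subset\Delta'$ be the finite set of elements all of whose $\xi_v$ have length at most $N-4$.

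\subsubsection{Most elements of $\Omega$ have length $n$}

The sections $f_v$ consist of permutations and of {\em deepest sections} in $K_h\wr Q$, indexed by $X^h$. Each deepest section consists of an element of $Q$ and of $|Q|$ {\em lamps} in $K_h$.

Pick $g\in\Omega$ uniformly at random, and represent it by $w\in F_0$. By Lemma \ref{contract}(2), applied in both towers, and with $\bar F_k$ embedded in $F_k$ through the spare factors, there are elements of $\Delta'$ which multiply one deepest section by an arbitrary element of the commutator subgroup of $K_h\wr Q$, and change no other deepest section, no permutation, no $\eta_v$ and no $\xi_v$. They preserve $\Omega$. Since $Q$ is perfect, this commutator subgroup consists of all elements whose lamps add up to zero. Hence, given the permutations down to depth $h$, the $Q$-coordinate of each deepest section is uniform. Given this coordinate too, each of its lamps is uniform in $K_h$. Similarly, each $\eta_v$ is equidistributed in cosets of $[E,E]$, which has index $6$.

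Lemma \ref{base} and Proposition \ref{piece} tell what the two labels of a section at depth $j+1\leq h$ should be. Each is the $K_{j+1}$-component of one lamp, and this lamp is selected by the permutations and one $Q$-coordinate. Call $g$ {\em generic} if
\begin{itemize}
\item all deepest sections have a nontrivial $Q$-coordinate and nonzero lamps;
\item for all $j<h$, all these would-be labels at depth $j+1$ have nonzero components in $K_j$ and in $A_j$;
\item all $\eta_v$ have length at most $N-4$.
\end{itemize}
The probability that $g$ is not generic is at most
$$r^h\Big(\frac1{|Q|}+\frac{|Q|}{|K_h|}\Big)+\sum_{j\geq0}2r^{j+1}\Big(\frac1{|K_j|}+\frac1{|A_j|}\Big)+6|V|Ce^{-c(t_0-4)}.$$
The first term tends to $0$. The second is at most $4\sum_{j\geq1}(r2^{-r})^j<1/20$. So the total is less than $1/5$ when $t_0$ and $h$ are large.

Let $g$ be generic. By Lemmas \ref{base} and \ref{side}, its deepest sections are $|Q|$-rigid. We climb from depth $h$ to depth $k$ by Proposition \ref{piece}, using Lemma \ref{side} to take care of spare factors. This shows that the $\bar F_k$-components of the sections of $w$ at depth $k$ are $N$-rigid in $P$. Since $\xi_v$ and $\eta_v$ have length at most $N-4$, Lemma \ref{side} with $L_1=\bar L_k$ shows that these sections are $N$-rigid in $P\times E\times\hat G_k\times F_k^{\ab}$.

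We then climb from depth $k$ to depth $0$ in the same way. At a depth $j$ carrying an earlier decoration, we apply Lemma \ref{side} with $L_1=L_j^0$. Its length assumption holds for large $h$, because $\Gamma_2$ is a fixed finite group. We conclude that $w$ is $n$-rigid in $\Delta'$. Thus at least $4/5$ of the elements of $\Omega$ have length exactly $n$.

\subsubsection{Most elements of the ball lie in $\Omega$}

Let $\hat\gamma$ be the growth function of $\hat G_k$, and put
$$Z=\big(|P|\,|E|\,\hat\gamma(N)\big)^{|V|}.$$
By Lemma \ref{contract}(2), every family of sections in the commutator subgroups of $P$, $E$ and $\hat G_k$ occurs in $\Delta'$. These subgroups have bounded index, and each of their cosets contains an element of length $\leq1$. Since $\hat\gamma(N-5)\geq c'\hat\gamma(N)$ with $c'>0$, we get $|\Omega|\geq c''Z$ with $c''>0$.

Let $g$ have length at most $n$, and let $N+j_v$ be the larger of the lengths of $\eta_v$ and $\xi_v$. Since $T(N)\leq\frac32rN$, we have $(2/3)^kn\leq|V|N$. So Lemma \ref{contract}(1) gives
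$$\sum_vj_v\leq C'.$$
The number of pairs $(\eta,\xi)$ of length at most $N+j$ is at most
$$C''e^{cj}\,|E|\,\hat\gamma(N)\ \text{ if } j\leq0,\qquad e^{\theta j}\,|E|\,\hat\gamma(N)\ \text{ if } j\geq0.$$
Here $\theta=\sup_{i\geq N}\log(\hat\gamma(i+1)/\hat\gamma(i))$ tends to $0$, because $\hat G_k$ has thin spheres.

If $\sum|j_v|=J$, the negative $j_v$ add up to at most $-(J-C')/2$. So the number of elements $g$ of the ball with $\sum|j_v|>J_0$ is at most a constant times
$$Z\sum_{J>J_0}(2J+1)^{|V|}e^{-cJ/2+\theta J}.$$
For large $J_0$ this is an arbitrarily small multiple of $Z$, uniformly for large $h$. If $\sum|j_v|\leq J_0$ and $g\notin\Omega$, then all $\xi_v$ have length at most $N+J_0$, and one of them has length greater than $N-4$. By thinness again, there are $o(Z)$ such elements.

So only $o(|\Omega|)$ elements of length $\leq n$ lie outside $\Omega$. It follows that
$$\gamma(n)\geq\tfrac45|\Omega|,\qquad\gamma(n-1)\leq\big(\tfrac15+o(1)\big)|\Omega|.$$
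This completes the proof of Proposition \ref{thick}.

\subsection{End of the proof of Theorem \ref{main}}
\label{end}

We first show that some group of subexponential growth does not have thin spheres. If one of the groups $\hat G_k$ does not, we are done, by Lemma \ref{subexp}. Assume that they all do.

We choose decorations $\Phi_1,\Phi_2,\ldots$ at depths $k_1<k_2<\cdots$, and radii $n_1<n_2<\cdots$. Let $\Delta_i$ be the image of $F_0$ in $G_0\times\Phi_1\times\cdots\times\Phi_i$. Given $k_i$, Proposition \ref{thick} provides $\Phi_i$ and $n_i$ such that $\gamma(n_i-1)\leq\frac12\gamma(n_i)$ in $\Delta_i$. Then choose $k_{i+1}$ so large that every element of length $\leq2n_i$ in $F_0$ which is trivial in $G_0$ is killed by the recursion to depth $k_{i+1}$. Such elements are trivial in all later decorations. Therefore the image $\Delta$ of $F_0$ in $G_0\times\prod_i\Phi_i$ has the same ball of radius $n_i$ as $\Delta_i$, and does not have thin spheres. For each $j$, the group $G_0$ and all but finitely many $\Phi_i$ factor through the recursion to depth $j$. By Lemma \ref{subexp}, $\Delta$ has subexponential growth.

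In either case, we have a group $\Gamma$ of subexponential growth, a finite symmetric generating set $S$ containing $1$, and $\rho<1$ such that $\gamma(n-1)\leq\rho\,\gamma(n)$ for infinitely many $n$. The group $\Gamma^p$, generated by $S^p$, has growth function $\gamma^p$. Choose $p$ such that $\rho^p\leq\eps$. Growth is still subexponential, and it is not polynomial, by \cite{Gro, Pa}.

\section{Coverings}

Here we prove Theorem \ref{cover}. Let $(\Gamma,S)$ be given by Theorem \ref{main}. A quasi-isometry would blur thick spheres, so we need a metric which reproduces word length $|g|$ up to an additive constant.

Let $Y$ be the sphere $S^m$ with $2|S|$ open balls removed. Index its boundary spheres $\partial_s$ by the generators $s$ of the free group on $S$ and their inverses. Gluing $\partial_s$ to $\partial_{s^{-1}}$ yields a closed manifold $\bar Y$ with free fundamental group. The map of this group to $\Gamma$ defines a regular covering, tiled by copies $gY$, $g\in\Gamma$. For any metric on $\bar Y$, it has subexponential growth.

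On the sphere $\partial_s=\partial_{s^{-1}}$, choose disjoint cubes $I_s$ and $I_{s^{-1}}$, identified with $[0,1]^{m-1}$. Choose disjoint closed intervals $J_s\subset[0,1]$. For $t\neq s^{-1}$, embed in $Y$ a box $[0,1]^{m-1}\times[0,1]$, with last coordinate $\tau$, joining the slab $\{x_1\in J_t\}$ of $I_s\subset\partial_{s^{-1}}$ to the slab $\{x_2\in J_s\}$ of $I_t\subset\partial_t$. We require that the induced map between slabs be affine in each coordinate separately. We also require that, near $\partial Y$, the $\tau$-lines be the lines of a fixed collar of the spheres in $\bar Y$, with the same parametrization. Since $m\geq3$, the boxes can be taken disjoint. As in Smale's horseshoe, every reduced word is followed by a concatenation of $\tau$-lines. Let $\Lambda\subset\bar Y$ be the compact union of those $\tau$-lines which are continued by another one at both ends.

For each $s$, choose a smooth function $f_s$ on $Y$, equal to $0$ on $\partial_s$ and to $1$ on the other boundary spheres, which is an affine function of $\tau$ near each box. Consider the following conditions on a Riemannian metric of $\bar Y$:
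$$|df_s|\leq1\ \text{ on $Y$ for all } s,\qquad|\partial_\tau|=1\ \text{ on }\Lambda.$$
They are convex in the metric, and they can be satisfied locally. Near a point of $\Lambda$, take the sum of $d\tau^2$ and of a metric on the level sets of $\tau$. Elsewhere, take a large multiple of any metric. A partition of unity gives a smooth metric satisfying both.

Let $o\in Y$. A path which crosses $Y$ between two distinct boundary spheres has length at least $1$. Lifting paths to the universal covering, one gets $d(o,gY)\geq|g|-1$. Extending a shortest word for $g$ by one letter at each end and following $\tau$-lines, one gets $d(o,gY)\leq|g|+O(1)$. So for some constant $C$ and all $n$,
$$vol(B(o,n-C/2))\leq\gamma(n-1)\,vol(Y),\qquad vol(B(o,n+C/2))\geq\gamma(n)\,vol(Y).$$
Theorem \ref{cover} follows.

\end{document}
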